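\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Theorem~\ref{thm:main}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Mmax}{\mathcal M_{\max}}

\title[Zero-entropy maximizing measures]{Zero-entropy maximizing measures for analytic hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jenkinson asked whether the unique maximizing measure of a real analytic function over the doubling map can have positive entropy, and Gao and Shen showed that it cannot, for any analytic expanding map of the circle. We settle the same question for real analytic Anosov diffeomorphisms and flows, and more generally for hyperbolic basic sets, in every dimension. For every real analytic function, the measures of zero entropy are dense among its maximizing measures. The proof rests on an analytic joint integrability theorem for the stable and unstable conditional measures of an ergodic measure. We give applications to geodesic flows and to Lyapunov optimization.
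\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Ergodic optimization studies the invariant measures that give a function its largest possible average. Its guiding principle is that, for a chaotic system and a regular function, these measures should have low complexity; we refer to \cite{Jen06,Jen19,Boc18} for surveys. Bousch \cite{Bou00} showed that they are Sturmian for trigonometric polynomials of degree one over the doubling map. Morris \cite{Mor08} proved that they have zero entropy for generic H\"older functions on subshifts of finite type. Contreras \cite{Con16} proved that they are periodic for generic Lipschitz functions over expanding maps, and this was extended to Axiom~A systems in \cite{HLMXZ}.

No such statement holds for \emph{every} smooth function, because any compact invariant set is the set of maxima of a $C^\infty$ function. Jenkinson \cite[Problem~3.12]{Jen06} therefore asked whether a real analytic function over the doubling map can have a unique maximizing measure of positive entropy (see also \cite[\S1]{Boc18}). Gao and Shen \cite{GS} answered this in the negative. They showed that over an analytic expanding circle map, all maximizing measures of an analytic function have zero entropy, unless the function is cohomologous to a constant. Recently Gao and Gao \cite{GG} gave another proof for the maps $x\mapsto dx$, by showing that an analytic function which is a H\"older coboundary on an invariant set of positive entropy is an analytic coboundary. Both proofs use a transversality theorem that is special to the circle. To our knowledge the question has remained open for Anosov systems, even for linear automorphisms of the $2$-torus.

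Let $T$ be a real analytic diffeomorphism or flow on a real analytic manifold. By a \emph{basic set} we mean a compact, transitive, locally maximal hyperbolic set $\Lambda$, without fixed points in the case of a flow. For $f$ continuous on $\Lambda$, let $\Mmax(f)$ be the set of invariant probability measures on $\Lambda$ that maximize $\int f\,d\mu$. It is non-empty, convex, and weak$^*$ compact. We prove our main result in Section~\ref{sec:proof}:

\begin{thm}\label{thm:main}
Let $\Lambda$ be a basic set of a real analytic diffeomorphism or flow, and let $f$ be real analytic near $\Lambda$. Then the measures of zero entropy form a dense $G_\delta$ subset of $\Mmax(f)$. In particular, $f$ has an ergodic maximizing measure of zero entropy, and a unique maximizing measure always has zero entropy.
\end{thm}

By the spectral decomposition, the same holds for all real analytic Anosov diffeomorphisms and flows on closed manifolds. There is no assumption on the dimension, on the Lyapunov exponents, or on the regularity of the invariant foliations.

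In this generality a function that is not cohomologous to a constant may well have \emph{some} maximizing measures of positive entropy (Example~\ref{eg:product}), so we cannot expect a transversality theorem. We show instead that the orbits of such a measure can be cut and reconnected at no cost.

Our strategy is as follows. After subtracting a constant, $f$ is a H\"older coboundary $g\circ T-g$ on the support of an ergodic maximizing measure $\mu$. We lift $\mu$ to the graph of $g$, which is invariant under the analytic skew product $(z,t)\mapsto(Tz,t+f(z))$. In Section~\ref{sec:hulls} we attach to the unstable and stable conditional measures their local analytic hulls $Z^u$ and $Z^s$. In Section~\ref{sec:formal} we try to fit these hulls, order by order, into a single manifold of dimension $\dim Z^u+\dim Z^s$. There is an obstruction at each order, and all of them vanish because the past carries only $o(n)$ information about the next $n$ symbols. In Section~\ref{sec:convergence} we show that the resulting formal manifold converges, by means of Siu's theorem on Lelong numbers. Finally, in Section~\ref{sec:splicing} we reconnect orbit segments that end and begin on the same manifold, in such a way that each segment almost determines the next.

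Several of these steps have antecedents. Gao and Gao \cite[\S2]{GG} use an entropy estimate for two conditionally independent pasts, and the proof of Proposition~\ref{prop:lift} uses a variant of that coupling. The passage from regularity along two laminations to joint regularity goes back to Journ\'e \cite{Jou88}, and joint integrability to finite order is studied for partially hyperbolic measures in \cite{EPZ}. Lemma~\ref{lem:slow} is an elementary substitute for Ruelle's ergodic theorem for compact operators \cite{Rue82}. The random matching in Section~\ref{sec:splicing} is an instance of the leftover hash lemma \cite{ILL}.

\section{Preliminaries}\label{sec:prelim}

In this section we set up a symbolic model that covers both diffeomorphisms and flows, and record the estimates on graph transforms that we shall need.

\subsection{Notation and conventions}

Until Section~\ref{sec:proof}, submanifolds and analytic sets are complex, and germs are identified with small representatives. The letter $C$ denotes a constant that may change from line to line. The objects that we attach to a point are specified by Borel conditions in Polish spaces of holomorphic maps. By the measurable selection theorem we may, and always do, choose them measurably for the completed measure. Besides the standard theorems of ergodic theory, including that of Oseledets, we use the following two results.

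\begin{thm}[\cite{Sav99,Bou01}]\label{thm:mane}
Let $\varphi$ be a H\"older function on an irreducible two-sided subshift of finite type with shift $S$, and suppose that its maximal ergodic average is $0$. Then $\varphi\le g\circ S-g$ for some H\"older function $g$.
\end{thm}

The two-sided statement reduces to the one-sided one by \cite[Lemma~1.6]{Bow75}.

\begin{thm}[\cite{Siu74}]\label{thm:siu}
Let $v\not\equiv-\infty$ be plurisubharmonic on a ball, and let $\varepsilon>0$. The points where the Lelong number of $v$ is at least $\varepsilon$ form a proper analytic subset.
\end{thm}

\subsection{Analytic models}

Let $\BB^u\subset\CC^{d_u}$ and $\BB^s\subset\CC^{d_s}$ be the unit balls. We write points of $\CC^{d_u}\times\CC^{d_s}\times\CC$ as $z=(u,s,t)$, and call $(u,s)$ the \emph{base point} and $t$ the \emph{height} of $z$. We describe hyperbolic maps in cross coordinates, as in \cite{Rug92}.

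\begin{defn}\label{defn:model}
An \emph{analytic model} consists of a finite directed graph with edge set $\mathcal A$ and, for each $e\in\mathcal A$, a bounded holomorphic map
\[(P_e,Q_e,\varphi_e):2\BB^u\times2\BB^s\to\tfrac1{100}\BB^u\times\tfrac1{100}\BB^s\times\CC.\]
We require that the rule
\[F_e:\bigl(P_e(u',s),\,s,\,t\bigr)\longmapsto\bigl(u',\,Q_e(u',s),\,t+\varphi_e(u',s)\bigr)\]
define a biholomorphism between open sets, and that $F_e^{\pm1}$ have bounded derivatives of each order.
\end{defn}

Let $\Sigma\subset\mathcal A^{\mathbb Z}$ be the space of bi-infinite paths and $S$ the shift. We write $F^n$ for the composition of the maps $F_e$ along a path of length $n$, when the path is clear. By Cauchy's estimate, $P_e$ and $Q_e$ are strong contractions on $\BB^u\times\BB^s$. Hence a base orbit $(u_i,s_i)_{0\le i\le n}$ along a given path is uniquely determined by $(s_0,u_n)$, which may be prescribed freely in the closed unit balls. For some $\theta<1$, the difference of two such orbits satisfies
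\begin{equation}\label{eq:hyp}
|\Delta u_i|+|\Delta s_i|\le C\bigl(\theta^i|\Delta s_0|+\theta^{n-i}|\Delta u_n|\bigr).
\end{equation}
Each $x\in\Sigma$ has a unique bi-infinite base orbit $(u_i,s_i)$. The \emph{potential} of the model is the H\"older function $\varphi(x):=\varphi_{x_0}(u_1,s_0)$, which we assume to be real.

Until Section~\ref{sec:proof} we fix a model and an ergodic measure $\mu$ on $\Sigma$ such that
\begin{equation}\label{eq:cob}
\varphi=g\circ S-g\quad\text{on }\supp\mu,\qquad\text{for some H\"older function }g.
\end{equation}
For $x\in\supp\mu$ we put $z_x:=(u_0,s_0,g(x))$, so that $F(z_x)=z_{Sx}$.

The \emph{past} of $x$ is $(x_i)_{i<0}$ and its \emph{future} is $(x_i)_{i\ge0}$. Let $\nu^u_x$ be $\mu$ conditioned on the past of $x$, and $\nu^s_x$ be $\mu$ conditioned on its future. We write
\[A_x:=\supp\nu^u_x,\qquad B_x:=\supp\nu^s_x,\qquad A_x^\ell:=\{y\in A_x\mid y_{[0,\ell)}=x_{[0,\ell)}\}.\]
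For a.e.\ $x$ we have $x\in A_x\subset\supp\mu$, and $S^\ell$ sends $\nu_x^u(\,\cdot\mid A_x^\ell)$ to $\nu^u_{S^\ell x}$. A statement holds \emph{for a.e.\ $y\in A_x$ near $x$} if it holds $\nu_x^u$-almost everywhere on some $A_x^\ell$. We use the same language for $B_x$.

Time reversal exchanges $u$ and $s$. Thus every statement below has a \emph{mirror} statement, which we shall also use.

\subsection{Stable and unstable graphs}

A \emph{stable graph} is the graph of a map $\tau=(\tau^u,\tau^t):\overline{\BB^s}\to\CC^{d_u}\times\CC$ that is continuous, holomorphic in the interior, and satisfies $\|\tau^u\|<1/10$. With the supremum norm, stable graphs form an open subset $\cG^s$ of a separable Banach space. The space $\cG^u$ of \emph{unstable graphs} $\sigma=(\sigma^s,\sigma^t)$ is defined symmetrically.

The bases of $\sigma\in\cG^u$ and $\tau\in\cG^s$ meet in exactly one point. We let $[\sigma,\tau]$ be the point of $\tau$ above it. Only the following properties of this bracket will be used, and they are symmetric in the two variables. It is holomorphic in $(\sigma,\tau)$. If $\sigma$ and $\tau$ meet, it is their common point. Finally, if $\sigma$ and $\tilde\sigma$ meet $\tau_0$ at the same point and have the same $r$-jet there, then
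\begin{equation}\label{eq:bracket}
[\sigma,\tau]-[\tilde\sigma,\tau]=O\bigl(\|\tau-\tau_0\|^{r+1}\bigr).
\end{equation}

Pulling back by $F_e$ defines a holomorphic graph transform $\Gamma_e:\cG^s\to\cG^s$. We put $\Gamma_x^n:=\Gamma_{x_0}\circ\dots\circ\Gamma_{x_{n-1}}$. If $(u_i,s_i)$ is the base orbit that has $s_0=s$ and ends on the base of $\tau$, then
\begin{equation}\label{eq:transform}
(\Gamma_x^n\tau)(s)=\Bigl(u_0,\ \tau^t(s_n)-\sum_{i<n}\varphi_{x_i}(u_{i+1},s_i)\Bigr).
\end{equation}
Unstable graphs are pushed forward in the same way. By \eqref{eq:hyp}, the oscillation of the height along a graph stays bounded under iterated transforms. All graphs below have uniformly bounded oscillation, and our constants may depend on this bound.

For $x\in\supp\mu$, let $\tau_x$ and $\sigma_x$ be the strong stable and unstable graphs through $z_x$. Explicitly, if $(u_i,s_i)_{i\ge0}$ is the forward base orbit along $x$ with $s_0=s$, then
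\begin{equation}\label{eq:leaf}
\tau_x(s)=\Bigl(u_0,\ \lim_{m\to\infty}\Bigl[g(S^mx)-\sum_{i<m}\varphi_{x_i}(u_{i+1},s_i)\Bigr]\Bigr).
\end{equation}
The limit is reached with error $O(\theta^m)$, and $\Gamma^n_x\tau_{S^nx}=\tau_x$.

\begin{lem}\label{lem:graphs}
After increasing $\theta<1$, the following hold for $x,y\in\supp\mu$.
\begin{enumerate}
\item If $\tau$ meets $\sigma_{S^nx}$, then $\Gamma^n_x\tau$ meets $\sigma_x$, and $\|\Gamma_x^n\tau-\tau_x\|\le C\theta^n$.
\item If $\tau$ and $\tilde\tau$ meet $\sigma_{S^nx}$ at the same point with the same $k$-jet, then $\|\Gamma^n_x\tau-\Gamma_x^n\tilde\tau\|\le C_k\theta^{kn}$.
\item If $x_{[0,n)}=y_{[0,n)}$, then $\|\tau_x-\tau_y\|\le C\theta^n$.
\end{enumerate}
In particular $\tau_x$ depends only on the future of $x$, and $\sigma_x$ only on its past.
\end{lem}

\begin{proof}
(1). The estimate for the bases is \eqref{eq:hyp}. The graph $\Gamma_x^n\tau$ meets $\sigma_x$ within $O(\theta^n)$ of $z_x$, so it remains to compare the variations in height of the two graphs. The $i$-th term of \eqref{eq:transform} contributes a double difference, in $s$ and in $\tau$, of size $O(\min\{\theta^i,\theta^{n-i}\})$. These add up to $O(\theta^{n/2})$.

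(2). The orbits in \eqref{eq:transform} end within $O(\theta^n)$ of the common point of $\tau$ and $\tilde\tau$, where these graphs differ by $O(\theta^{kn})$. Now apply \eqref{eq:hyp} with $\Delta s_0=0$.

(3). Stop at $m=\lfloor n/2\rfloor$ in \eqref{eq:leaf}. The two orbits are $O(\theta^{n-i})$-close at time $i$, and $g(S^mx)-g(S^my)$ is exponentially small because $g$ is H\"older.
\end{proof}

\subsection{Jets}

If $\tau$ meets $\sigma_x$ at $(u,s,t)$, we put $j_k(\tau):=(u,D\tau(s),\dots,D^k\tau(s))$. This is a point of a finite-dimensional vector space $J_k$. We abbreviate $j_k(y):=j_k(\tau_y)$ for $y\in A_x$.

By adding small polynomials to $\tau_x$ we obtain a holomorphic right inverse $\iota_x$ of $j_k$. It takes values in graphs meeting $\sigma_x$, satisfies $\iota_x(j_k(x))=\tau_x$, and is defined on a ball about $j_k(x)$ whose radius depends only on $k$. The $k$-jet of $\Gamma_x^n\tau$ depends only on that of $\tau$, through the map
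\[\gamma^n:=j_k\circ\Gamma^n_x\circ\iota_{S^nx}.\]
The map $\gamma^1$ is a local biholomorphism, with uniform bounds on it and on its inverse. By Lemma~\ref{lem:graphs}(1) and the Schwarz lemma,
\begin{equation}\label{eq:jets}
|\gamma^n(j)-j_k(x)|\le C_k\theta^n|j-j_k(S^nx)|.
\end{equation}
We let $\Omega_k(x)$ be a smaller ball of uniform radius about $j_k(x)$, on which all compositions of these maps are defined.

\section{Conditional hulls and their tangent distributions}\label{sec:hulls}

Here we construct the analytic hulls of the conditional measures. We then show in Proposition~\ref{prop:lift} that, to every finite order, the family of stable graphs through $A_x$ does not depend on the past of $x$.

\begin{lem}\label{lem:slow}
Let $k\ge0$ and $\lambda>0$. For a.e.\ $x$ there is a finite-dimensional space $\cV_x$ of bounded holomorphic functions on $\Omega_k(x)$ with the following property. Let $\rho>0$, let $n$ be large in terms of $\rho$, and let $H$ be holomorphic with $|H|\le1$ on the $\rho$-ball about $j_k(S^{-n}x)$. Then some $G\in\cV_x$ satisfies
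\[\sup_{\Omega_k(x)}|H\circ\gamma^n-G|\le C(x,\rho)e^{-\lambda n}.\]
\end{lem}

\begin{proof}
Choose $N$ with $\theta^N\le e^{-3\lambda}$. Composition with $\gamma^1$, followed by truncation, defines a linear cocycle on Taylor polynomials of degree $N$, which is bounded and has a bounded inverse. If $(p_i)$ is an orbit of this cocycle, with $p_i$ based at $j_k(S^{-i}x)$, then \eqref{eq:jets} gives
\begin{equation}\label{eq:telescope}
\sup_{\Omega_k(x)}|p_{i+1}\circ\gamma^{i+1}-p_i\circ\gamma^i|\le C\|p_{i+1}\|e^{-3\lambda i}.
\end{equation}
Let $p_n$ be the Taylor polynomial of $H$, so that $H\circ\gamma^n-p_n\circ\gamma^n=O(e^{-3\lambda n})$. Split its orbit as $p_i=p_i'+p_i''$, where $p'$ belongs to the Lyapunov exponents $\ge-2\lambda$ and $p''$ to the others. By the theorem of Oseledets,
\begin{align*}
\|p_i'\|&\le C(x,\rho)e^{2\lambda(i-n)+\lambda i/2}&&(i\ge n),\\
\|p_i''\|&\le C(x,\rho)e^{-2\lambda(n-i)+\lambda n/2}&&(0\le i\le n).
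\end{align*}
Summing \eqref{eq:telescope} over $i<n$ shows that $p_n''\circ\gamma^n=O(e^{-\lambda n})$. Summing over $i\ge n$ shows that $G:=\lim p_i'\circ\gamma^i$ exists and lies within $O(e^{-\lambda n})$ of $p_n'\circ\gamma^n$. The function $G$ depends linearly on $p_0'$, and we let $\cV_x$ be the image of this linear map.
\end{proof}

Fix $\ell_0$ such that $j_k(A_x^{\ell_0})$ is contained in $\Omega_k(x)$ for all $x$. Let $\cV_x^0\subset\cV_x$ be the subspace of functions vanishing on this set. Finitely many evaluations at points of the set span the dual of $\cV_x/\cV_x^0$, and they still do so after a small perturbation. Hence there are $\kappa(x)>0$ and finitely many cylinders $I_1,\dots,I_q\subset A_x^{\ell_0}$ of positive $\nu_x^u$-measure such that
\begin{equation}\label{eq:sample}
\operatorname{dist}(G,\cV^0_x)\le\kappa(x)^{-1}\max_i|G(j_k(y_i))|\qquad\text{for all }G\in\cV_x\text{ and all }y_i\in I_i.
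\end{equation}

\begin{prop}\label{prop:hull}
For each $k\ge0$ there are an integer $a_k$ and, for a.e.\ $x$, a germ $Z_k(x)\subset J_k$ of $a_k$-dimensional submanifold at $j_k(x)$, such that:
\begin{enumerate}
\item $j_k(y)\in Z_k(x)$ for all $y\in A_x$ near $x$, and $\gamma^1(Z_k(Sx))=Z_k(x)$;
\item $(j_k)_*\nu_x^u$ gives no mass to locally closed analytic sets of dimension less than $a_k$;
\item $Z_k(y)$ is the germ of $Z_k(x)$ at $j_k(y)$, for a.e.\ $y\in A_x$ near $x$; and
\item for $K\ge k$, the projection $J_K\to J_k$ restricts to a submersion $Z_K(x)\to Z_k(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a_k$ be the least dimension of a locally closed submanifold that is charged by $(j_k)_*\nu^u_x$, for a set of $x$ of positive measure. Then (2) holds. Call a germ $V$ of $a_k$-dimensional submanifold at $j_k(x)$ a \emph{carrier} if $\nu_x^u(j_k^{-1}V\mid A_x^n)\to1$. By (2) there is at most one carrier. By the martingale theorem, carriers exist on a set of positive measure. This set is invariant, so a.e.\ $x$ has a carrier $Z_k(x)$, and carriers are equivariant.

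Choose $\rho>0$ and a set $E$ of positive measure on which the following holds. The carrier is defined by a map $H$ to $\CC^{\dim J_k-a_k}$, bounded by $1$ on the $\rho$-ball; the singular values of $DH$ at the center are at least $\rho$; and $\nu_x^u(H\circ j_k=0\mid A_x^n)\to1$ uniformly on $E$. For a.e.\ $x$ there are arbitrarily large $n$ with $S^{-n}x\in E$. For such $n$, the map $H\circ\gamma^n\circ j_k$ vanishes somewhere in each cylinder $I_i$. By Lemma~\ref{lem:slow} and \eqref{eq:sample}, $H\circ\gamma^n$ lies within $O(e^{-\lambda n})$ of a map $G$ with components in $\cV_x^0$. The singular values of $D(H\circ\gamma^n)$ at $j_k(x)$ are at least $\rho e^{-Cn}$, where $C$ does not depend on $\lambda$. Taking $\lambda>C$, we find that $G$ is a submersion at $j_k(x)$. Its zero set contains $j_k(A_x^{\ell_0})$, so its germ is the carrier. This proves (1).

Statement (3) follows from (1) and (2). They also show that the projection sends $Z_K(x)$ into $Z_k(x)$, with generic rank $a_k$. The critical locus is then a proper analytic subset of $Z_K(x)$ and has no mass. By (3), statement (4) holds at a.e.\ $y\in A_x$ near $x$, and hence almost everywhere.
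\end{proof}

\begin{defn}\label{defn:hull}
The \emph{unstable hull} $Z^u(x)$ is the germ at $z_x$ of the part of $\sigma_x$ lying over $Z_0(x)$. The \emph{stable hull} $Z^s(x)\subset\tau_x$ is its mirror. We write $a:=\dim Z^u(x)$ and $b:=\dim Z^s(x)$.
\end{defn}

\begin{defn}\label{defn:distribution}
A \emph{distribution} at $\tau_0\in\cG^s$ is a linear functional $\delta$ on germs of holomorphic functions at $\tau_0$ such that, for every small ball $U$ about $\tau_0$, its restriction to $H^\infty(U)$ is a norm limit of finite linear combinations of point evaluations. It has \emph{order} $\le r$ if it kills all germs that are $O(\|\tau-\tau_0\|^{r+1})$. If $\tau_0=\tau_x$, it is \emph{tangent to $A_x$} if it kills all germs that vanish at $\tau_y$ for all $y\in A_x$ near $x$.

We let $\cD^u(x)$ be the space of distributions of finite order at $\tau_x$ that are tangent to $A_x$, and also to $A_{x'}$ for $\nu_x^s$-a.e.\ $x'$. Its mirror $\cD^s(x)$ consists of distributions at $\sigma_x$.
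\end{defn}

The definition makes sense because $\tau_{x'}=\tau_x$ for $x'\in B_x$. These spaces are stable under multiplication by holomorphic germs. Distributions preserve holomorphic dependence on parameters, and distributions in different variables commute, because point evaluations have these properties.

\begin{prop}\label{prop:lift}
Let $k,r\ge0$. For a.e.\ $x$, every linear functional $\delta$ on $r$-jets of functions on $Z_k(x)$ at $j_k(x)$ has a lift $\tilde\delta\in\cD^u(x)$ of order $\le r$. That is, $\tilde\delta\Psi=\delta H$ whenever $\Psi=H\circ j_k$ on the graphs near $\tau_x$ that meet $\sigma_x$.
\end{prop}

\begin{proof}
By linearity it suffices to treat one measurable choice $\delta=\delta_x$.

\emph{Construction.} Let $D_k(x)$ be the space of functionals in the statement. The inverse of $\gamma^1_*$ defines a cocycle $D_k(x)\to D_k(Sx)$, whose norm is at most $e^{c_1-1}$ for some $c_1\ge1$. Fix $K\ge k$ such that $\lambda:=K\log(1/\theta)>2c_1$. By Proposition~\ref{prop:hull}(4), the equivariant map $D_K(x)\to D_k(x)$ is onto. It kills the Oseledets spaces with exponent greater than $c_1-1$. Hence $\delta$ has a preimage whose orbit $\delta_n\in D_K(S^nx)$ satisfies $\|\delta_n\|\le C(x)e^{c_1n}$. From now on we work with $K$-jets, and put
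\[\tilde\delta\Psi:=\lim_{n\to\infty}\delta_n\bigl(\Psi\circ\Gamma_x^n\circ\iota_{S^nx}\bigr).\]
The graphs $\Gamma_{x_n}(\iota_{S^{n+1}x}(j))$ and $\iota_{S^nx}(\gamma^1(j))$ have the same $K$-jet. By Lemma~\ref{lem:graphs}(2), consecutive terms of this sequence differ by $O(e^{(c_1-\lambda)n})$, uniformly for $\Psi$ bounded by $1$ on a given ball about $\tau_x$. Thus $\tilde\delta$ is a distribution of order $\le r$ that lifts $\delta$.

\emph{Common futures.} Let $\mathbb P_n$ be the law of a pair $(x,x')$ of $\mu$-distributed points that share the word $W=x_{[0,n)}$ and are independent given $W$. Let $\xi,\xi'$ be their pasts. The mutual information satisfies
\[I(W;\xi'\mid\xi)\le I(W,\xi;\xi')=I(W;\xi')=H(W)-nh(\mu)=o(n).\]
Fix $\varepsilon\in(0,1/2)$ with $e^{c_1\varepsilon}\theta<1$, an even integer $L$, and $\kappa>0$. By the chain rule there is an even $m=m(n)\in[\varepsilon n/2,\varepsilon n]$ such that
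\[I\bigl(x_{[m,m+L)};\xi'\mid\xi,x_{[0,m)}\bigr)\to0.\]
By Pinsker's inequality, with probability tending to $1$, every word $v$ of length $L$ with $\nu^u_{S^mx}[v]\ge\kappa$ has positive probability given $(\xi,\xi',x_{[0,m)})$. Almost surely, a word that has positive probability given both pasts has positive probability given each of them. So, with probability tending to $1$, for each such $v$ there exist
\begin{equation}\label{eq:common}
y\in A_x^m\quad\text{and}\quad y'\in A^m_{x'}\quad\text{with}\quad y_{[m,m+L)}=v,\qquad y_{[0,n)}=y'_{[0,n)}.
\end{equation}

\emph{Approximate tangency.} Fix an integer $\ell$ and a ball $U\subset\cG^s$, and consider only those $x'$ for which $\tau_{x'}$ lies in the concentric ball of half the radius. Let $N_{x'}(\tilde\delta_x)$ be the supremum of $|\tilde\delta_x\Psi|$ over the holomorphic $\Psi$ on $U$ that are bounded by $1$ and vanish at all $\tau_{y'}\in U$ with $y'\in A_{x'}^\ell$. We claim that $N_{x'}(\tilde\delta_x)\to0$ in $\mathbb P_n$-probability.

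Put $X:=S^mx$, which has law $\mu$. Outside a set of arbitrarily small probability, all our constants at $x$ and at $X$ are bounded. For suitable $L$ and $\kappa$, we may also assume there that the cylinders in \eqref{eq:sample} at $X$ have length $L$ and measure at least $\kappa$. Given $\Psi$, apply Lemma~\ref{lem:slow} at $X$ to $H:=\Psi\circ\Gamma_x^{m/2}\circ\iota_{S^{m/2}x}$. Together with Lemma~\ref{lem:graphs}(2), this gives $G\in\cV_X$ such that
\begin{equation}\label{eq:approx}
\Psi(\Gamma_x^m\tau)=H\bigl(\gamma^{m/2}j_K(\tau)\bigr)+O(e^{-\lambda m/2})=G(j_K(\tau))+O(e^{-\lambda m/2})
\end{equation}
whenever $\tau$ meets $\sigma_X$ and $j_K(\tau)\in\Omega_K(X)$. For $y,y'$ as in \eqref{eq:common} we have $\Psi(\tau_{y'})=0$, so $\Psi(\tau_y)=O(\theta^n)$ by Lemma~\ref{lem:graphs}(3). Taking $\tau=\tau_{S^my}$ in \eqref{eq:approx} and using \eqref{eq:sample}, we obtain
\[\operatorname{dist}(G,\cV_X^0)=O(\theta^n+e^{-\lambda m/2}).\]
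The elements of $\cV^0_X$ vanish on $Z_K(X)$ by Proposition~\ref{prop:hull}, so $\delta_m$ kills them. Using \eqref{eq:approx} once more, we get
\[|\tilde\delta_x\Psi|\le Ce^{c_1m}\bigl(\theta^n+e^{-\lambda m/2}\bigr)\to0.\]
This proves the claim. The same estimate with $x'=x$ and $y'=y$ shows that $\tilde\delta_x$ is tangent to $A_x$.

\emph{Passage to the limit.} The functionals $\tilde\delta_x$ lie in a separable subspace of $H^\infty(U)^*$, on which $N_{x'}$ is a continuous seminorm for each fixed $x'$. Under $\mathbb P_n$, the law of $x$ given $x'$ is $\mu(\,\cdot\mid x_{[0,n)}=x'_{[0,n)})$. By the martingale theorem, for a.e.\ $x'$ the corresponding law of $\tilde\delta_x$ converges weakly to its law under $\nu^s_{x'}$. The claim therefore gives $N_{x'}(\tilde\delta_x)=0$ for a.e.\ $x'$ and $\nu^s_{x'}$-a.e.\ $x$. The law of this pair is symmetric. Letting $\ell$ vary, and $U$ range over a countable base of balls, we conclude that $\tilde\delta_x\in\cD^u(x)$.
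\end{proof}

\section{Formal joint integrability}\label{sec:formal}

We now show that the stable hulls at the points of $A_x$ sweep out a formal manifold of dimension $a+b$.

We first choose coordinates adapted to $x$. Put $\tilde u:=u-\tau_x^u(s)$ and $\tilde s:=s-\sigma^s_x(u)$. Let $\xi\in\CC^a$ be the orthogonal projection of $\tilde u$ to the image under $d\tilde u$ of the tangent space of $Z^u(x)$. Let $\eta=\pi(\tilde s)\in\CC^b$ be the corresponding projection for $Z^s(x)$. Let $\zeta$ consist of the remaining components of $\tilde u$ and $\tilde s$, together with $t-g(x)$. The change of coordinates $z\mapsto(\xi,\eta,\zeta)$ and its inverse have derivatives bounded uniformly in $x$. Note that $\eta$ vanishes on $\sigma_x$ and $\xi$ vanishes on $\tau_x$.

By Proposition~\ref{prop:lift} with $k=0$, and by its mirror, there are $\delta_\alpha\in\cD^u(x)$ and $\delta'_\alpha\in\cD^s(x)$ of order $\le|\alpha|$ such that, for all multi-indices $\alpha$ and $\beta$,
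\begin{equation}\label{eq:dual}
\delta_\alpha\bigl(\xi[\sigma_x,\cdot]^\beta\bigr)=\mathbf 1_{\alpha=\beta},\qquad\delta'_\alpha\bigl(\eta[\cdot,\tau_x]^\beta\bigr)=\mathbf 1_{\alpha=\beta}.
\end{equation}

\begin{lem}\label{lem:taylor}
For a.e.\ $x'\in B_x$ near $x$, the function $\xi$ is a coordinate on $Z^u(x')$. Let $G$ be holomorphic near $z_x$. For each $\beta$ there is a holomorphic germ $C_\beta$ at $\sigma_x$ such that $C_\beta(\sigma_{x'})$ is the coefficient of $(\xi-\xi(z_{x'}))^\beta$ in $G|_{Z^u(x')}$, for a.e.\ $x'\in B_x$ near $x$. On graphs meeting $\tau_x$, the germ $C_\beta$ depends only on the $|\beta|$-jet. If $\delta\in\cD^u(x)$ has order $\le r$, then
\begin{equation}\label{eq:expand}
\delta\bigl(G[\sigma,\cdot]\bigr)=\sum_{|\beta|\le r}C_\beta(\sigma)\,\delta\Bigl(\bigl(\xi[\sigma,\cdot]-\xi[\sigma,\tau_x]\bigr)^\beta\Bigr)
\end{equation}
at $\sigma=\sigma_{x'}$, for all $x'\in B_x$ near $x$.
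\end{lem}

\begin{proof}
For $y\in A_{x'}$ near $x'$ we have $[\sigma_{x'},\tau_y]=z_y\in Z^u(x')$. So, for a.e.\ $x'$, a given $\delta\in\cD^u(x)$ kills $G_1[\sigma_{x'},\cdot]$ whenever $G_1$ vanishes on $Z^u(x')$. In particular, the $a$ vectors $\delta_\alpha([\sigma_{x'},\cdot])$ with $|\alpha|=1$ are tangent to $Z^u(x')$. They depend continuously on $\sigma_{x'}$, and at $\sigma_x$ they are dual to $d\xi$. This proves the first claim.

Near $z_{x'}$, the function $G$ is the sum of its Taylor polynomial of degree $r$ in $\xi$ on $Z^u(x')$, a function vanishing on $Z^u(x')$, and a term that is $O(|z-z_{x'}|^{r+1})$. This gives \eqref{eq:expand} for a.e.\ $x'$ near $x$, with the Taylor coefficients in place of $C_\beta(\sigma)$. Taking $\delta=\delta_\alpha$ for $|\alpha|\le r$, we obtain a square linear system for these coefficients. Its entries are holomorphic in $\sigma$, and its matrix is the identity at $\sigma_x$. By \eqref{eq:bracket}, on graphs meeting $\tau_x$ the entries depend only on the $r$-jet. Solving the system with $r=|\beta|$ defines $C_\beta$. Finally, \eqref{eq:expand} extends to all $x'\in B_x$ near $x$ by continuity.
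\end{proof}

We say that a holomorphic germ $G$ at $z_x$ is \emph{$m$-flat} if $G|_{Z^s(y)}$ vanishes to order at least $m$ at $z_y$, for a.e.\ $y\in A_x$ near $x$. By the mirror of Lemma~\ref{lem:taylor}, $\eta$ is a coordinate on these $Z^s(y)$, and it vanishes at $z_y$.

\begin{prop}\label{prop:formal}
For a.e.\ $x$ there is a formal series $\psi=\sum_{j\ge0}\psi_j(\xi,\eta)$, where $\psi_j$ is homogeneous of degree $j$ in $\eta$ and holomorphic near $\xi=0$, with the following properties. We write $\psi_{\le r}:=\sum_{j\le r}\psi_j$.
\begin{enumerate}
\item The components of $\zeta-\psi_{\le r}(\xi,\eta)$ are $(r+1)$-flat.
\item If $G$ is $(r+1)$-flat, then $G(\xi,\eta,\psi_{\le r})=O(|\eta|^{r+1})$.
\item If $\psi$ converges near the origin then, for each $r$, the restriction of $\zeta-\psi$ to $Z^u(x')$ vanishes to order at least $r$ at $z_{x'}$, for a.e.\ $x'\in B_x$ near $x$.
\end{enumerate}
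\end{prop}

\begin{proof}
Let $G$ be $m$-flat, and let $C_\beta$ be as in Lemma~\ref{lem:taylor}. For $\delta'\in\cD^s(x)$ put $R_{\delta'}(\tau):=\delta'(G[\cdot,\tau])$. We claim that all elements of $\cD^s(x)$ of order less than $m$ kill all the $C_\beta$.

Suppose that this is known for orders less than some $\ell\le m$, which is vacuous for $\ell=0$. Let $\delta'$ have order $\le\ell$. For any germ $\Phi$, the distribution $(\Phi-\Phi(\sigma_x))\delta'$ has order less than $\ell$, so $\delta'(C_\beta\Phi)=\delta'(C_\beta)\Phi(\sigma_x)$. Since $\delta'$ is tangent to $B_x$, we may apply it to \eqref{eq:expand}. We obtain
\begin{equation}\label{eq:exchange}
\delta(R_{\delta'})=\sum_\beta\delta'(C_\beta)\,\delta\bigl(\xi[\sigma_x,\cdot]^\beta\bigr)\qquad\text{for all }\delta\in\cD^u(x).
\end{equation}
Now $\delta'$ is also tangent to $B_y$ for a.e.\ $y\in A_x$. If $\ell<m$, flatness gives $R_{\delta'}(\tau_y)=0$ for $y\in A_x$ near $x$, so the left side of \eqref{eq:exchange} is zero. Taking $\delta=\delta_\beta$ gives $\delta'(C_\beta)=0$. This proves the claim, and shows that \eqref{eq:exchange} holds for all $\delta'$ of order $\le m$.

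(1). Write $G|_{Z^s(y)}=\sum_{|\beta|=m}e_\beta(y)\eta^\beta+O(|\eta|^{m+1})$. We must show that $e_\beta(y)$ is a holomorphic function of $\xi(z_y)$. Let $|\alpha|=m$. By \eqref{eq:bracket}, on graphs meeting $\sigma_x$ we have $R_{\delta_\alpha'}=H\circ j_m$ with $H$ holomorphic. By \eqref{eq:exchange} and Proposition~\ref{prop:lift}, the Taylor series of $H$ on $Z_m(x)$ is $\sum_\beta\delta_\alpha'(C_\beta)\xi^\beta$. Since $\xi$ is a submersion on $Z_m(x)$, it follows that $R_{\delta'_\alpha}(\tau_y)$ is a holomorphic function of $\xi(z_y)$. On the other hand, tangency to $B_y$ gives
\[R_{\delta'_\alpha}(\tau_y)=\sum_{|\beta|=m}e_\beta(y)\,\delta'_\alpha\bigl(\eta[\cdot,\tau_y]^\beta\bigr).\]
Writing $u_y$ for the $u$-coordinate of $z_y$, we have
\[\eta[\sigma,\tau_y]=\pi\bigl((\sigma^s-\sigma_x^s)(u_y)\bigr)+O(\|\sigma-\sigma_x\|^2).\]
Hence the matrix of this linear system is a holomorphic function of $u_y$, and so of $\xi(z_y)$. It is the identity at $y=x$ by \eqref{eq:dual}. Therefore $e_\beta(y)=\hat e_\beta(\xi(z_y))$ for a.e.\ $y$ near $x$, with $\hat e_\beta$ holomorphic, and $G-\sum\hat e_\beta(\xi)\eta^\beta$ is $(m+1)$-flat. Starting from the components of $\zeta$, which are $0$-flat, we construct $\psi$ by induction.

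(2). Suppose that the lowest non-zero term of $G(\xi,\eta,\psi_{\le r})$ in $\eta$ has degree $m\le r$. Restricting to $Z^s(y)$ and using (1), we see that its coefficients vanish at $\xi(z_y)$ for a.e.\ $y$ near $x$. This contradicts Proposition~\ref{prop:hull}(2).

(3). Let $G$ be a component of $\zeta-\psi$. It is $m$-flat for all $m$, so each $C_\beta$ is killed by all of $\cD^s(x)$. By the mirror of Proposition~\ref{prop:lift}, $C_\beta$ vanishes on the mirror of $Z_{|\beta|}(x)$. Thus $C_\beta(\sigma_{x'})=0$ for $x'\in B_x$ near $x$.
\end{proof}

We write $\cY_x$ for the \emph{formal manifold} defined by $\psi$. By this we mean the system of graphs $\zeta=\psi_{\le r}(\xi,\eta)$, each taken up to contact of order $r$ along $Z^u(x)=\{\eta=0,\ \zeta=\psi_0\}$. Flatness is preserved by $F$, so Proposition~\ref{prop:formal}(2) gives $F(\cY_x)=\cY_{Sx}$. So far the neighborhoods involved may shrink as $r$ grows. Recurrence shows that they need not.

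\begin{lem}\label{lem:continuation}
For a.e.\ $x$, all the $\psi_j$ extend holomorphically to a common ball in $\xi$. Moreover, for a.e.\ $y\in A_x$ near $x$, the formal manifolds $\cY_y$ and $\cY_x$ coincide near $z_y$.
\end{lem}

\begin{proof}
Choose a small ball on which $\psi_0$ and $\psi_1$ are holomorphic, and let $\Delta\subset\sigma_x$ be the corresponding piece of $Z^u(x)$. Fix $r$. By recurrence there are $\rho>0$, $\ell$, and arbitrarily large $n$ such that at $X=S^{-n}x$ the function $\psi_{\le r}$ is defined for $|\xi|<\rho$, and Proposition~\ref{prop:formal}(1) holds a.e.\ on $A^\ell_X$.

For large $n$, the connected set $F^{-n}\Delta$ lies over $\{|\xi|<\rho\}$. It is contained in the graph of $\psi_0$ at $X$, by the identity principle. The image under $F^n$ of the graph of $\psi_{\le r}$ at $X$ is thus a manifold containing $\Delta$. Along $\Delta$ it is tangent to the graph of $\psi_{\le1}$ at $x$, again by the identity principle. So it is a graph over $(\xi,\eta)$ near $\Delta$, and its Taylor coefficients in $\eta$ extend $\psi_0,\dots,\psi_r$.

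Since $S^{-n}A_x\subset A_X^\ell$, the extended function $\zeta-\psi_{\le r}$ vanishes to order $r+1$ on $Z^s(y)$ for a.e.\ $y\in A_x$ with $z_y\in\Delta$. This set of $y$ does not depend on $r$. The second claim now follows from Proposition~\ref{prop:hull}(3) and from Proposition~\ref{prop:formal}(2), applied at $y$.
\end{proof}

\section{Analytic joint integrability}\label{sec:convergence}

The purpose of this section is to prove the following result.

\begin{thm}\label{thm:integrable}
Assume \eqref{eq:cob}. For a.e.\ $x$ there is a germ $Y_x$ of $(a+b)$-dimensional submanifold at $z_x$, which is a graph over $(\xi,\eta)$, such that:
\begin{enumerate}
\item $Y_x$ contains $Z^u(x)$ and $Z^s(x)$, and $F(Y_x)=Y_{Sx}$; and
\item $Y_y$ is the germ of $Y_x$ at $z_y$, for a.e.\ $y\in A_x$ near $x$ and for a.e.\ $y\in B_x$ near $x$.
\end{enumerate}
\end{thm}

We measure the divergence of $\psi$ by the plurisubharmonic functions
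\[w_{k,x}(\xi):=\max\Bigl\{0,\ \max_{3\le j\le k}\frac{\log\|\psi_j(\xi,\cdot)\|}{j-2}\Bigr\},\]
where the norm is the supremum over $|\eta|\le1$. The integer $j_0$ below is fixed in Lemma~\ref{lem:transport}. We call a set $E$ \emph{uniform} if there is $\rho>0$ such that, for all $x\in E$, the conclusion of Lemma~\ref{lem:continuation} holds on $\{|\xi|<5\rho\}$, and $\psi_0,\dots,\psi_{j_0}$ are bounded there by a common constant. Uniform sets can have measure arbitrarily close to $1$. For $x\in E$ we put
\[m_k(x):=\sup_{|\xi|\le\rho}w_{k,x},\qquad M_k(x):=\sup_{|\xi|\le4\rho}w_{k,x}.\]
We call $y\in A_x$ \emph{attached} to $x$ if $\xi_y:=\xi(z_y)$ satisfies $|\xi_y|\le\rho/4$ and $\cY_y=\cY_x$ near $z_y$. In particular $x$ is attached to itself.

The idea is that stable contraction forces $w_{k,x}$ to dip sharply near a definite proportion of the points $\xi_y$, which a plurisubharmonic function cannot do. We first state the three lemmas that make this precise, and prove them after deducing the theorem.

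\begin{lem}\label{lem:transport}
There are $0<c\le C_1$ and $j_0\ge2$, depending only on the model, with the following property. For each uniform set $E$ there is $n_0$ such that, if $x\in E$, $y$ is attached to $x$, $n\ge n_0$, and $S^ny\in E$, then for all $k$
\begin{align}
M_k(S^ny)&\le m_k(x)+C_1n,\label{eq:forward}\\
\sup_{|\xi-\xi_y|\le e^{-C_1n}}w_{k,x}(\xi)&\le\max\{m_k(S^ny)-cn,\ C_1n\}.\label{eq:backward}
\end{align}
\end{lem}

\begin{lem}\label{lem:rising}
Let $m:E\to[0,\infty)$ be measurable and let $n_1\ge2$. Call $y\in E$ \emph{rising} if $m(y)\ge8C_1n_1$ and
\[m(S^ny)>m(y)+cn/2\quad\text{whenever }n_1\le n\le m(y)/(4C_1)\text{ and }S^ny\in E.\]
Then the rising points have measure at most $1-p$, where $p:=c/(100C_1)$.
\end{lem}

\begin{lem}\label{lem:lelong}
Let $\nu$ be a finite measure on $\{|\xi|\le\rho/4\}\subset\CC^a$ that gives no mass to proper analytic sets, and let $D,\varepsilon>0$. As $r_0\to0$,
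\[\nu\Bigl\{\xi\ \Big|\ \sup_{B(\xi,r)}v\le\varepsilon\log r\ \text{ for some }r\le r_0\Bigr\}\to0,\]
uniformly over the plurisubharmonic $v\le D$ on $\{|\xi|<4\rho\}$ with $\sup_{|\xi|\le\rho}v=0$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:integrable}]
We first show that $\psi$ converges near the origin for a.e.\ $x$. This is an invariant property, so suppose that it fails almost everywhere. Choose a uniform set $E$ of measure greater than $1-p/10$. Then $m_k\to\infty$ a.e.\ on $E$.

Let $E_{k,D}:=\{x\in E\mid M_k(x)>m_k(x)+D\}$. Along a typical orbit we can select visits to $E_{k,D}$ that are at least $n_0$ apart and have lower frequency at least $\mu(E_{k,D})/n_0$. Between two consecutive selected visits at distance $n$, the value of $m_k$ increases by at most $C_1n-D$, by \eqref{eq:forward}. Since $m_k\ge0$, we get $\mu(E_{k,D})\le C_1n_0/D$. Fix $D$ so that this is less than $p/10$.

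Choose $x$ according to $\mu$, and then $y$ according to $\nu_x^u(\,\cdot\mid A_x^\ell)$, so that $y$ also has law $\mu$. By Lemma~\ref{lem:continuation}, we can fix $\ell$ so that the probability that $x\in E$ and $y$ is not attached to $x$ is less than $p/10$. Put $y_0:=S^{n_0}y$. Let $n_1\ge4C_1n_0/c$, and take $k$ so large that $m_k\ge8C_1n_1$ on $E$ outside a set of measure $p/10$. By Lemma~\ref{lem:rising} with $m=m_k$, with probability at least $p/2$ all of the following hold:
\begin{itemize}
\item $x\in E\setminus E_{k,D}$, and $y$ is attached to $x$;
\item $y_0\in E$ and $m_k(y_0)\ge8C_1n_1$, but $y_0$ is not rising.
\end{itemize}
In this event there is $n\in[n_1,m_k(y_0)/(4C_1)]$ with $S^ny_0\in E$ and $m_k(S^ny_0)\le m_k(y_0)+cn/2$. Put $r:=e^{-2C_1n}$. Applying \eqref{eq:backward} at time $n+n_0\le2n$, and \eqref{eq:forward} at time $n_0$, we obtain
\[\sup_{B(\xi_y,r)}w_{k,x}\le m_k(y_0)-\frac{cn}2\le m_k(x)-\frac{cn}4=m_k(x)+\frac c{8C_1}\log r.\]
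Now apply Lemma~\ref{lem:lelong} for each fixed $x$, with $v=w_{k,x}-m_k(x)$ and with $\nu$ the law of $\xi_y$ on attached points. Its hypothesis holds by Proposition~\ref{prop:hull}(2). By dominated convergence, the probability of our event tends to $0$ as $n_1\to\infty$, uniformly in $k$. This is a contradiction.

Let $Y_x$ be the graph of $\psi$. It is equivariant, contains $Z^u(x)$, and satisfies (2) along $A_x$ by Lemma~\ref{lem:continuation}. The mirror construction gives a manifold $Y_x'$ of the same dimension, which contains $Z^s(x)$ and satisfies (2) along $B_x$. By Proposition~\ref{prop:formal}(3) and the mirror of Proposition~\ref{prop:formal}(2), the function $\zeta-\psi$ vanishes to infinite order on $Y_x'$. Hence $Y_x'=Y_x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transport}]
We treat $F^n$ and $F^{-n}$ together. One of the points $x$ and $S^ny$ is the source, and the other is the target, whose data we mark with primes. Let $z$ be a point of the unstable hull of the source with $|\xi(z)|\le\rho/2$. Suppose that its image $z'$ lies in the hull of the target, with $|\xi'(z')|\le4\rho$, and that the two formal manifolds correspond near these points.

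Put $L:=e^{C_0n}$. If $C_0$ is large in terms of the model, then $F^{\pm n}$ is defined on the $L^{-1}$-neighborhood of $z$, and its first two derivatives are at most $L^{1/2}$ there. Constants depending on $E$ will be absorbed by taking $n_0$ large. Put $R:=\min\{e^{-m_k},L^{-10}\}$, with $m_k$ taken at the source. Since $\|\psi_j\|\le R^{2-j}$ for $3\le j\le k$ and $|\xi|\le\rho$, the first two derivatives of $\psi_{\le k}$ are bounded in terms of $E$ on the box
\[|\xi-\xi(z)|\le L^2R,\qquad|\eta|\le R/2.\]
So the image of its graph is parametrized by a map $(\xi,\eta)\mapsto(\xi',\eta',\zeta')$ whose first two derivatives are at most $L$. At the center, the differential of $(\xi',\eta')$ has an inverse of norm at most $L$, because the slope of the target is bounded. This differential is block triangular, since $\eta'=0$ when $\eta=0$. Let $B:=\partial\eta'/\partial\eta$.

We solve for $(\xi,\eta)$, given $\xi'=\xi'(z')$ and $|\eta'|\le R/(4\|B^{-1}\|)$. The solution of the linearized equation has $|\eta|\le R/4$ and $|\xi-\xi(z)|\le L^2R/4$. On the box, the nonlinear correction has size $O(L^6R^2)$, which is much smaller than $R$, and Lipschitz constant $O(L^4R)$. By the contraction principle there is a holomorphic solution in the box. Along it, the second derivative of $\zeta'$ with respect to $\eta'$ is at most $L^6$. Up to degree $k$, the Taylor series of $\zeta'$ in $\eta'$ is that of the target. Cauchy's estimate therefore gives
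\begin{equation}\label{eq:cauchy}
\|\psi'_j(\xi'(z'),\cdot)\|\le L^6\bigl(4\|B^{-1}\|/R\bigr)^{j-2}\qquad(3\le j\le k).
\end{equation}

For \eqref{eq:forward}, the source is $x$. The map $F^{-n}$ sends the whole piece $\{|\xi'|\le4\rho\}$ of the hull at $S^ny$ to within $C\theta^n$ of $z_y$. Since $y$ is attached to $x$, the identity principle shows that our suppositions hold at every point of this piece. Now \eqref{eq:cauchy} and $\|B^{-1}\|\le L$ give \eqref{eq:forward} with $C_1:=20C_0$.

For \eqref{eq:backward}, the source is $S^ny$. The map $F^n$ sends the piece $\{|\xi-\xi_y|\le e^{-C_1n}\}$ of the hull at $x$ close to $z_{S^ny}$, so our suppositions hold again. Here $B^{-1}$ describes the action of $F^n$ transversally to the unstable graph, so $\|B^{-1}\|\le C(E)\theta^n$ by \eqref{eq:hyp}. Writing $\theta=e^{-3c}$, we get $4\|B^{-1}\|\le e^{-2cn}$. Take $j_0\ge2+6C_0/c$. For $j>j_0$, \eqref{eq:cauchy} gives
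\[\frac{\log\|\psi_j'\|}{j-2}\le\max\{m_k(S^ny),10C_0n\}-cn.\]
The terms with $j\le j_0$ are bounded on $E$, and hence are at most $C_1n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rising}]
Suppose not. By the maximal ergodic inequality, there is a set of $y$ of positive measure such that, for every $N\ge1$, at most $2pN$ of the points $y,\dots,S^{N-1}y$ fail to be rising. In particular $y$ is rising.

We construct rising times $0=t_0<t_1<\cdots$ such that, with $m_i:=m(S^{t_i}y)$,
\[m_i/(8C_1)\le t_{i+1}-t_i\le m_i/(4C_1).\]
Given $t_0,\dots,t_i$, we have $m_i\ge ct_i/2$. The window for $t_{i+1}$ contains at least $m_i/(16C_1)$ integers, and they are all less than some integer $N\le3m_i/c$. Since $6p/c<1/(16C_1)$, one of them is a rising time.

Now $m_i\to\infty$, and $m(S^ny)\ge m_i$ whenever $t_i+n_1\le n\le t_{i+1}$ and $S^ny\in E$. The remaining times have density zero. So the orbit of $y$ visits each set $\{x\in E\mid m(x)\le M\}$ with frequency zero, contrary to Birkhoff's theorem.
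\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lelong}]
The sets are empty if $a=0$, so let $a\ge1$. Suppose that the sets belonging to functions $v_i$ and thresholds $r_{0,i}\to0$ have measure bounded below. Our normalized family is relatively compact in $L^1_{\mathrm{loc}}$, so we may assume that $v_i$ converges to a plurisubharmonic $v\not\equiv-\infty$. The points $\xi$ lying in infinitely many of the sets have positive measure. For such a $\xi$, let $r_i\to0$ be the corresponding radii. The supremum of $v_i$ over $B(\xi,r)$ is convex in $\log r$. Hence, for fixed $r\le\rho$ and large $i$,
\[\sup_{B(\xi,r)}v_i\le D+\frac{\log(\rho/r)}{\log(\rho/r_i)}(\varepsilon\log r_i-D)\longrightarrow D+\varepsilon\log(r/\rho).\]
Thus $v$ has Lelong number at least $\varepsilon$ at $\xi$. By Theorem~\ref{thm:siu}, these points lie in a proper analytic set, which is a contradiction.
\end{proof}

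\section{Splicing and measures of zero entropy}\label{sec:splicing}

In this section we use the manifolds $Y_x$ to reconnect orbit segments without changing the average of $\varphi$, and then prove the Main Theorem.

\subsection{Labels}

Fix $\varepsilon>0$. By Theorem~\ref{thm:integrable} there are a set $E$ of measure greater than $1-\varepsilon$ and a small $\rho>0$ such that, for $x\in E$, the germ $Y_x$ is represented by a graph over $\{|\xi|<\rho,\ |\eta|<\rho\}$ whose base lies in $\BB^u\times\BB^s$. Its slice $\{\xi=0\}$ extends $Z^s(x)$, and therefore lies in $\tau_x$.

Fix $\ell\ge1$ so large that any forward transform $\sigma$ of an unstable graph along $x_{[-\ell,0)}$ satisfies $\|\sigma^s-\sigma^s_x\|<\rho/2$. For such a $\sigma$, consider
\[\Delta_x(\sigma):=\bigl\{z\in Y_x\ \big|\ \eta=\pi\bigl((\sigma^s-\sigma_x^s)(u)\bigr)\bigr\}.\]
For each $\xi$, the right side of this equation is a holomorphic map from the $\rho$-ball in $\eta$ to the $\rho/2$-ball, so it has a unique fixed point. Thus $\Delta_x(\sigma)$ is a graph over $\{|\xi|<\rho\}$. It contains $\sigma\cap Y_x$.

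Partition the bounded set $\{z_x\mid x\in\supp\mu\}$ into finitely many Borel pieces of diameter less than $\rho/10$. Let $U(x)$ be the open $\rho/10$-neighborhood of the piece containing $z_x$. For $x\in E$, let $Y(x)$ be the connected component of $Y_x\cap U(x)$ that contains $z_x$. It is a closed submanifold of $U(x)$.

\begin{defn}\label{defn:label}
The \emph{label} of $x$ is $\mathcal L(x):=(x_{[-\ell,0)},U(x),Y(x))$ if $x\in E$, and $\mathcal L(x):=x$ otherwise. An unstable graph $\sigma$ \emph{fits} $x\in E$ if it is a forward transform along $x_{[-\ell,0)}$ and $\sigma\cap Y(x)$ has dimension at least $a$ at some point.
\end{defn}

Whether $\sigma$ fits $x$ depends only on $\mathcal L(x)$, and $\sigma_x$ fits $x$. Two connected closed submanifolds of $U(x)$ with a common germ are equal. So Theorem~\ref{thm:integrable}(2) shows that $\mathcal L|_E$ is essentially countably valued for a.e.\ $\nu^u_x$, and also for a.e.\ $\nu^s_x$.

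\begin{lem}\label{lem:fit}
There is $n_0$ with the following property. If $\sigma$ fits $x\in E$, $n\ge n_0$, and $S^nx\in E$, then the forward transform of $\sigma$ along $x_{[0,n)}$ fits $S^nx$.
\end{lem}

\begin{proof}
The manifold $\Delta_x(\sigma)$ is connected of dimension $a$ and contains $\sigma\cap Y_x$. Hence $\Delta_x(\sigma)\subset\sigma$. It meets the slice $\{\xi=0\}$ of $Y_x$ in a point $z$. The map $F^n$ is holomorphic near this slice, and sends it to within $C\theta^n$ of $z_{S^nx}$. The equations of $Y_{S^nx}$, composed with $F^n$, vanish on $Y_x$ near $z_x$. By the identity principle they vanish on $Y_x$ near the whole slice. Therefore, for large $n$, $F^n$ sends the germ of $\Delta_x(\sigma)$ at $z$ into $Y(S^nx)$, and also into the transform of $\sigma$.
\end{proof}

\subsection{Lowering the entropy}

\begin{prop}\label{prop:lower}
Let $\mu$ be an ergodic measure satisfying \eqref{eq:cob}. Then $\mu$ is a weak$^*$ limit of invariant measures $\mu'$ with $\int\varphi\,d\mu'=0$ and $h(\mu')\to0$.
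\end{prop}

\begin{proof}
We may assume that $h:=h(\mu)>0$. Let $0<\varepsilon<h/2$, define labels as above, and let $n$ be large. Put $W^+(x):=x_{[0,n)}$ and $W^-(x):=x_{[-n,0)}$.

\emph{Hashing.} By Birkhoff's theorem, $-\frac1n\log\nu_x^u[W^+(x)]\to h$ almost everywhere. On $E$, the label takes countably many values given the past. So, with probability at least $1-2\varepsilon$, the word $W^+$ has conditional probability at most $e^{-(h-\varepsilon)n}$ given the past and the label. The same holds for $W^-$, given the future and the label.

Let $N:=\lceil e^{(h-2\varepsilon)n}\rceil$, and let $\chi:\mathcal A^n\to\{1,\dots,N\}$ be a uniformly random function. Suppose that $q$ is a measure on $\mathcal A^n$ of mass $|q|\le1$ whose atoms are at most $e^{-(h-\varepsilon)n}$. Computing variances and using the Cauchy--Schwarz inequality, we find
\[\mathbb E\sum_{i=1}^N\Bigl|q(\chi^{-1}(i))-\frac{|q|}N\Bigr|\le\Bigl(N\sum_wq(w)^2\Bigr)^{1/2}\to0.\]
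Hence, for each sign, the law of $(\mathcal L,\chi(W^\pm))$ has expected total variation distance at most $2\varepsilon+o(1)$ from the product of the law of $\mathcal L$ and the uniform law.

By the Shannon--McMillan theorem there is a set $\mathcal W$ of at most $e^{(h+\varepsilon)n}$ words with probability $1-o(1)$. Call $w$ \emph{good} if $w\in\mathcal W$ and at most $e^{4\varepsilon n}$ words of $\mathcal W$ share its value under $\chi$. The expected number of such words is at most $1+e^{3\varepsilon n}$, so the expected probability that $W^+$ is not good is $o(1)$. We fix $\chi$ for which this probability and the two distances above add up to at most $5\varepsilon$.

\emph{The new measure.} The laws of $(\mathcal L,\chi(W^-))$ and $(\mathcal L,\chi(W^+))$ have the same first marginal and are $5\varepsilon$-close. So there is a coupling $(X,x)$ of $\mu$ with itself such that $\mathcal L(X)=\mathcal L(x)$ almost surely, and $\chi(W^-(X))=\chi(W^+(x))$ with probability at least $1-5\varepsilon$. Let $(x^{(i)})_{i\in\mathbb Z}$ be the stationary Markov chain in which each pair $(S^nx^{(i)},x^{(i+1)})$ has this law. Put $W_i:=W^+(x^{(i)})$.

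The label determines the vertex at time $0$, so the words $W_i$ concatenate to a path $\omega\in\Sigma$. Its law is $S^n$-invariant. Let $\mu'$ be the average of the first $n$ shifts of this law. Each $W_i$ has the law given by $\mu$, so $\mu'$ and $\mu$ differ by at most $L/n$ on any cylinder of length $L$. With probability at least $1-10\varepsilon$, the word $W_1$ is good and $\chi(W_1)=\chi(W_0)$. Therefore
\[h(\mu')\le\frac1nH(W_1\mid W_0)\le\frac{\log2}n+4\varepsilon+10\varepsilon\log|\mathcal A|.\]

\emph{The integral.} By Birkhoff's theorem, it suffices to show that almost surely the Birkhoff sums of $\varphi$ along $\omega$ are bounded along a subsequence. Since $\varphi$ is H\"older, this property depends only on the tail of $\omega$. Note that $x^{(i+1)}=S^nx^{(i)}$ unless both of these points lie in $E$. If $x^{(i)}\in E$ for only finitely many $i\ge0$, then $\omega$ shares its tail with a point of $\supp\mu$, and \eqref{eq:cob} applies.

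Otherwise, let $i_0<i_1<\cdots$ be the indices $i\ge0$ with $x^{(i)}\in E$. Let $\sigma_0$ be the unstable graph of $x^{(i_0)}$, and let $\sigma_k$ be its forward transform along $\omega$, from time $ni_0$ to time $ni_k$. Between times $ni_k$ and $ni_{k+1}$, the path $\omega$ follows the orbit of $x^{(i_k)}$. This orbit arrives at a point of $E$ with the same label as $x^{(i_{k+1})}$. By Lemma~\ref{lem:fit} and induction, $\sigma_k$ fits $x^{(i_k)}$ for every $k$. In particular every $\sigma_k$ meets a fixed bounded set. Its height has bounded oscillation, so the heights on all the $\sigma_k$ are uniformly bounded.

Finally, let $\omega'$ have the past of $x^{(i_0)}$ and the future of $S^{ni_0}\omega$. The point of $\sigma_0$ above the base point of $\omega'$ is carried to a point of $\sigma_k$, and its height changes by the corresponding Birkhoff sum along $\omega'$. These sums are therefore bounded.
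\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:proof}

It remains to pass from basic sets to analytic models.

\begin{mthm}
Let $\Lambda$ be a basic set of a real analytic diffeomorphism or flow, and let $f$ be real analytic near $\Lambda$. Then the measures of zero entropy form a dense $G_\delta$ subset of $\Mmax(f)$.
\end{mthm}

\begin{proof}
Subtracting a constant, we may assume that the maximal average of $f$ is $0$. By \cite{Bow75,Bow73}, $\Lambda$ is a H\"older factor of an irreducible subshift of finite type $(\Sigma_0,S_0)$, or of a H\"older suspension of one in the case of a flow. Choose $m$ so large that $m$ symbolic steps contract the stable bundle, and expand the unstable bundle, by a factor of at least $10^3$.

Consider the graph whose vertices are the words indexed by $[-N,N]$ and whose edges are the words indexed by $[-N,N+m]$. Its path space $(\Sigma,S)$ is conjugate to $(\Sigma_0,S_0^m)$. For each vertex choose a point of $\Lambda$ coded by it, and a real analytic chart centered there whose axes are isometrically tangent to the unstable and stable spaces. For a flow, this is a chart on an analytic transversal. We take these charts with uniformly bounded complex extensions, and magnify them by a large factor.

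Each edge defines an analytic transition map between two charts, given by $T^m$ or by a Poincar\'e map. It also defines an analytic function $\varphi_e$, which is the sum or the integral of $f$ along the transition. If first the magnification and then $N$ are large, the complexified transitions are as close as we wish, on any fixed ball, to block diagonal linear maps with the above rates. They therefore form an analytic model. Its potential $\varphi$ is, up to a H\"older coboundary, the sum or the integral of $f$ over $m$ symbolic steps.

Averaging or suspending, and then projecting, gives a continuous map $\Pi$ from the $S$-invariant probability measures onto the invariant probability measures on $\Lambda$. The numbers $\int f\,d\Pi(\mu)$ and $\int\varphi\,d\mu$ have the same sign, and $h(\Pi(\mu))\le Ch(\mu)$ by Abramov's formula. So $\Pi$ maps $\Mmax(\varphi)$ onto $\Mmax(f)$.

Let $\mu\in\Mmax(\varphi)$ be ergodic. Theorem~\ref{thm:mane}, applied to the irreducible component that carries $\mu$, gives \eqref{eq:cob}. By Proposition~\ref{prop:lower}, $\mu$ is a limit of maximizing measures whose entropy tends to $0$. Finite convex combinations of ergodic measures are dense in $\Mmax(\varphi)$, and entropy is affine. It follows that $\{\mu\in\Mmax(f)\mid h(\mu)<\varepsilon\}$ is dense for every $\varepsilon>0$. This set is also open, because entropy is upper semicontinuous for expansive systems. Baire's theorem completes the proof.
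\end{proof}

Almost every ergodic component of a maximizing measure of zero entropy is again maximizing and of zero entropy. This gives the last assertion of Theorem~\ref{thm:main}.

\section{Geodesic flows and Lyapunov optimization}\label{sec:applications}

The geodesic flow of a closed, negatively curved, real analytic Riemannian manifold is a transitive analytic Anosov flow. Thus Theorem~\ref{thm:main} has the following immediate consequence.

\begin{cor}\label{cor:geodesic}
On the unit tangent bundle of such a manifold, every real analytic function has a maximizing measure of zero entropy for the geodesic flow.
\end{cor}

The unstable Jacobian of an analytic diffeomorphism is in general only H\"older. Since Theorem~\ref{thm:main} holds in every dimension, it nevertheless applies. This gives an invertible counterpart of the result of \cite{GS} on Lyapunov optimizing measures.

\begin{cor}\label{cor:lyapunov}
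Let $\Lambda$ be a basic set of a real analytic diffeomorphism $T$. Among the invariant measures on $\Lambda$ that maximize the integrated sum of the positive Lyapunov exponents, those of zero entropy are dense. The same holds for the minimizing measures.
\end{cor}

\begin{proof}
Let $\widehat T$ be the analytic diffeomorphism induced by $T$ on the bundle of tangent $d_u$-planes, where $d_u=\dim E^u$. The set $\widehat\Lambda:=\{(z,E^u(z))\mid z\in\Lambda\}$ is invariant and projects homeomorphically to $\Lambda$. Along $\widehat\Lambda$ the tangent space of the fiber is $\operatorname{Hom}(E^u,E^s)$, which is uniformly contracted. Hence $\widehat\Lambda$ is hyperbolic. It is locally maximal, because $\Lambda$ is, and because a plane whose backward orbit stays close to $E^u$ must equal $E^u$. For an analytic Riemannian metric, the function $f(z,V):=\log|\det DT(z)|_V|$ is analytic. Its integral is the integrated sum of the positive exponents. Now apply Theorem~\ref{thm:main} to $\widehat\Lambda$ and $\pm f$.
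\end{proof}

\section{Examples}\label{sec:examples}

We close with two examples showing that neither the conclusion nor the hypothesis of Theorem~\ref{thm:main} can be improved in the obvious way.

\begin{eg}\label{eg:product}
Let $A$ be a hyperbolic automorphism of $\mathbb T^2$, let $T=A\times A$ on $\mathbb T^4$, and let $f(z)=\cos2\pi z_1+\cos2\pi z_2$. The maximizing measures are the products $\delta_0\times\nu$, where $\delta_0$ is the point mass at the origin and $\nu$ is any $A$-invariant measure. So $f$ is not cohomologous to a constant, and yet it has maximizing measures of positive entropy. The dichotomy of \cite{GS} therefore does not extend to all Anosov diffeomorphisms.
\end{eg}

\begin{eg}\label{eg:smooth}
Let $\Lambda$ be a basic set of a diffeomorphism that is not a periodic orbit. An iterate of $T$ has a full shift as a subsystem. By \cite{Gri73}, $\Lambda$ therefore contains a compact, uniquely ergodic set $K$ of positive entropy. Let $f\le0$ be a $C^\infty$ function whose zero set is $K$. Its unique maximizing measure has positive entropy. Thus Theorem~\ref{thm:main} fails for smooth functions on every such basic set.
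\end{eg}

\end{document}
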